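\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\Fa}{\widehat F}
\newcommand{\ca}{\widehat c}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\mCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}

\title{The contact invariant of a planar open book}
\author{Claude}
\date{Autonomous unpublished manuscript}

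\begin{document}

\begin{abstract}
We express the Heegaard Floer contact invariant of any planar open book
as the relative invariant of a 4--manifold built from its monodromy.
This strengthens a theorem of Ozsv\'ath, Stipsicz and Szab\'o. We deduce
that $c^+$ vanishes unless the twisting numbers of the monodromy satisfy
the hypermetric inequalities, and we prove that these imply every
homogeneous linear constraint. As an application, we find a non-planar
contact 3--manifold with a Legendrian surgery to a planar one.
\end{abstract}

\maketitle

\section{Introduction}

By work of Giroux~\cite{Giroux}, each contact structure on a closed
3--manifold is supported by an open book. It is called \emph{planar} if
the pages can be chosen of genus zero. Etnyre~\cite{Etnyre} showed that
overtwisted structures are planar, and that symplectic fillings of planar
structures are negative definite. Heegaard Floer homology gives an
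obstruction which does not refer to fillings.

\begin{theorem}[Ozsv\'ath--Stipsicz--Szab\'o, \cite{OSS}]\label{t:oss}
If $(Y,\xi)$ is planar, then $c^+(\xi)\in U^k\cdot HF^+(-Y)$ for every
$k\geq0$. \qed
\end{theorem}

Wendl~\cite{WendlH} proved an analogue in embedded contact homology for
partially planar manifolds. These results do not decide whether the
invariant vanishes, and they give no information on $L$--spaces. The later
obstructions of Wand~\cite{Wand} and of Ghiggini, Golla and
Plamenevskaya~\cite{GGP} rest on Wendl's description of the fillings of
planar manifolds~\cite{Wendl,NW}, so they require a filling.

Our purpose is to compute the contact invariant of a planar open book. Let
$S$ be a disk with $n\geq1$ holes, with outer boundary $B_0$ and inner
boundaries $B_1,\dots,B_n$. An element $\phi$ of its mapping class group
$\Gamma_S$ is a framed pure braid on $n$ strands. The contact manifold
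$(Y_\phi,\xi_\phi)$ supported by $(S,\phi)$ is, smoothly, the result of
surgery on the closure of this braid. Let $A_\phi$ be the linking matrix,
and let $X_\phi$ be the trace of the surgery with its orientation reversed.
Thus $\partial X_\phi=-Y_\phi$. The 2--handles give spheres
$\Sigma_1,\dots,\Sigma_n\subset X_\phi$ with intersection matrix $-A_\phi$.
Define $\SpinC$ structures on $X_\phi$ by
\[
\langle c_1(\ft_0),\Sigma_i\rangle=(A_\phi)_{ii},\qquad
\ft_b=\ft_0+\PD\Big(\sum b_i\Sigma_i\Big)\quad(b\in\Z^n),
\]
and put $\mathcal B=\{0,e_1,\dots,e_n\}\subset\Z^n$.

\begin{theorem}\label{t:formula}
Let $\phi\in\Gamma_S$ be arbitrary. For one of the two coherent
orientations of the braid,
\[
\ca(\xi_\phi)=\Fa_{X_\phi,\ft_b}(1)\in\HFa(-Y_\phi)
\qquad\text{for every }b\in\mathcal B .
\]
In particular $\ca(\xi_\phi)$ lifts to $HF^-(-Y_\phi)$, and
$c^+(\xi_\phi)=F^+_{X_\phi,\ft_0}(\theta)$, where $\theta$ is the lowest
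generator of $HF^+(S^3)$.
\end{theorem}

We use coefficients in $\F=\Z/2\Z$. Theorem~\ref{t:formula} and
Theorem~\ref{t:vanish}(1) below also hold over $\Z$, up to sign, with the
same proofs. Since $\theta$ is divisible by every power of $U$,
Theorem~\ref{t:oss} follows. The closest earlier formula is due to
Matkovi\v c~\cite{Matkovic} and Cavallo--Matkovi\v c~\cite{CM}. It
identifies $\ca$ with the relative invariant of a plumbing for
zero-twisting structures on small Seifert spaces.

Write $\phi$ as a product of Dehn twists. For $0\leq i<j\leq n$, the
\emph{twisting number} $w_\phi(i,j)$ is the signed count of twists along
curves separating $B_i$ from $B_j$. These numbers record the image of
$\phi$ in the abelianization of $\Gamma_S$, cf.~\cite{PV}. A real function
$w$ on such pairs is \emph{hypermetric}~\cite{DL} if
\[
\sum_{0\leq i<j\leq n}b_ib_j\,w(i,j)\leq0
\qquad\text{for all integers $b_0,\dots,b_n$ with }\sum b_i=1 .
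\]

\begin{theorem}\label{t:vanish}
Let $\phi\in\Gamma_S$, let $A=A_\phi$, and let $a\in\Z^n$ be the diagonal
of $A$.
\begin{enumerate}
\item If $c^+(\xi_\phi)\neq0$, then $w_\phi$ is hypermetric.
\item If $Y_\phi$ is a rational homology sphere, then $c^+(\xi_\phi)\neq0$
if and only if $A$ is positive definite and
\[
d(Y_\phi,\ft_0|_{Y_\phi})=\tfrac14\big(a^TA^{-1}a-n\big).
\]
\end{enumerate}
\end{theorem}

The simplest hypermetric inequalities are the triangle inequalities. These
already follow from Baldwin's capping off theorem~\cite{Baldwin}; see
\cite{CKK,Lekili} for related vanishing results. Our next theorem shows that
the full list in part (1) cannot be enlarged.

\begin{theorem}\label{t:optimal}
There is an integer $C\geq0$, depending only on $n$, with the following
property. If $\phi_0\in\Gamma_S$ and $w_{\phi_0}$ is hypermetric, then there
is $\phi\in\Gamma_S$ with
\[
w_\phi(i,j)=w_{\phi_0}(i,j)+2C\ \text{ for all } i<j,
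\qquad c^+(\xi_\phi)\neq0 .
\]
Consequently, the closed convex cone spanned by
$\{w_\phi : c^+(\xi_\phi)\neq0\}$ is exactly the cone of hypermetric
functions.
\end{theorem}

\begin{remark}
If $\xi_\phi$ is fillable, then $\phi$ is a product of right--handed
twists~\cite{Wendl,NW}, so $w_\phi$ lies in the \emph{cut cone}. On seven or
more points the cut cone is strictly smaller than the hypermetric
cone~\cite{DL}. Thus Theorem~\ref{t:optimal} cannot be proved by
constructing fillings. Our proof gives a large value of $C$, and we do not
know whether one can always take $C=0$.
\end{remark}

Theorem~\ref{t:formula} leads to obstructions which do not mention the open
book. We normalize $d_3$ so that it vanishes for the standard $S^3$.

\begin{cor}\label{c:obstruction}
Let $\xi$ be a planar contact structure with $c^+(\xi)\neq0$ on a rational
homology sphere $Y$.
\begin{enumerate}
\item $Y$ bounds a simply connected, positive definite 4--manifold, and
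$d(Y,\fs)\leq0$ for some $\fs\in\SpinC(Y)$.
\item Let $V$ be a smooth negative definite 4--manifold bounded by $Y$.
Suppose that $\fs(\xi)$ extends to $\fu\in\SpinC(V)$ with
$c_1(\fu)^2+b_2(V)=4d_3(\xi)$. Then $H_2(V;\Z)/\mathrm{Tors}$ is isometric to
the orthogonal complement, in a negative diagonal lattice $\Z^N$, of a set
of vectors with all entries in $\{0,1\}$.
\end{enumerate}
\end{cor}

\begin{cor}\label{c:nonfill}
There is an $L$--space carrying a contact structure which is neither
fillable nor planar.
\end{cor}

Neither Theorem~\ref{t:oss} nor a restriction on fillings can detect such an
example. Corollary~\ref{c:obstruction}(2) has another feature. The
conclusion of Theorem~\ref{t:oss} passes from the convex end of a Stein
cobordism to the concave end, and the possibility that planarity itself does
so is raised in \cite[Section~1]{GGP}. Our condition does not pass in this
way, and we obtain a counterexample.

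\begin{cor}\label{c:surgery}
There is a non-planar, Stein fillable contact 3--manifold from which one
Legendrian surgery produces a planar contact structure on the lens space
$L(15,14)$. In particular, Legendrian surgery can decrease the support genus.
\end{cor}

When $V$ is Stein, Corollary~\ref{c:obstruction}(2) can also be read off
from \cite{Wendl} and \cite[Section~2]{GGP}. Those results therefore give a
second way to verify the example in Corollary~\ref{c:surgery}.

Section~\ref{s:background} collects the background on open books and Floer
homology. In Section~\ref{s:proof} we prove Theorems~\ref{t:formula}
and~\ref{t:vanish} and the corollaries. There we follow the strategy of
\cite{OSS}, which compares an open book with a model $L$--space, but we keep
track of a 4--manifold bounded by the model. In Section~\ref{s:optimal} we
prove Theorem~\ref{t:optimal}.

\section{Open book decompositions and Heegaard Floer homology}
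\label{s:background}

\subsection{Planar open books}

For an essential simple closed curve $\gamma\subset S$, let $t_\gamma$ be the
right--handed Dehn twist, and let $v_\gamma\in\{0,1\}^n$ be the nonzero
vector recording the holes inside $\gamma$. Let
$\phi=\prod t_{\gamma_\alpha}^{\epsilon_\alpha}$ with $\epsilon_\alpha=\pm1$,
and write $v_\alpha=v_{\gamma_\alpha}$. A surgery diagram for $Y_\phi$
consists of $n$ zero--framed unknots running through the holes, together with
the curves $\gamma_\alpha$, placed on successive pages and framed by
$-\epsilon_\alpha$. Blowing down the $\gamma_\alpha$ gives the framed braid
closure. Hence $A_\phi=\sum\epsilon_\alpha v_\alpha v_\alpha^T$.

With $a$ the diagonal of $A_\phi$, and $b_0=1-b_1-\dots-b_n$, define
\begin{equation}\label{e:q}
q_\phi(b)=\tfrac12\big(b^TA_\phi b-a\cdot b\big)
=\sum_\alpha\epsilon_\alpha\binom{v_\alpha\cdot b}{2}
=-\tfrac12\sum_{0\leq i<j\leq n}b_ib_j\,w_\phi(i,j).
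\end{equation}
The function $q_\phi$ vanishes on $\mathcal B$. It is non-negative on $\Z^n$
exactly when $w_\phi$ is hypermetric.

Write $M_\phi=-Y_\phi=\partial X_\phi$. Suppose that $\phi$ is obtained from a
word $\phi'$ by inserting left--handed twists along
$\gamma_1,\dots,\gamma_N$. Attaching $(-1)$--framed 2--handles along these
curves gives a cobordism $W\colon M_{\phi'}\to M_\phi$, which we call a
\emph{twist cobordism}. The curves bound disjoint disks in the surgery
diagram, so they can be blown down:
\begin{equation}\label{e:blow}
X_{\phi'}\cup W\cong X_\phi\#N\mCP,\qquad
\Sigma_i'=\Sigma_i-\sum_\alpha v_\alpha(i)E_\alpha .
\end{equation}
Here the $E_\alpha$ are the exceptional classes, and primes refer to
$X_{\phi'}$. Consider the $\SpinC$ structure on this manifold which equals
$\ft_0$ on $X_\phi$ and has $\langle c_1,E_\alpha\rangle=-1$ for all
$\alpha$. By \eqref{e:blow} it restricts to $\ft_0'$ on $X_{\phi'}$. We denote
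its restriction to $W$ by $\fk$.

\subsection{Heegaard Floer homologies}

We place the generator $1\in HF^-(S^3)$ in degree zero. A 4--manifold with
connected boundary is viewed as a cobordism from $S^3$ by removing a ball. On
a cobordism $W$ between rational homology spheres, the map $F^\circ_{W,\fu}$
has degree
\[
\deg\fu=\tfrac14\big(c_1(\fu)^2-2\chi(W)-3\sigma(W)\big).
\]
When $A_\phi$ is positive definite, this gives
\begin{equation}\label{e:deg}
\deg\ft_0=\tfrac14\big(n-a^TA_\phi^{-1}a\big),\qquad
\deg\ft_b=\deg\ft_0-2q_\phi(b).
\end{equation}
For a rational homology sphere $M$, the correction term
$d(M,\fs)=-d(-M,\fs)$ is the highest degree of a homogeneous element of
$HF^-(M,\fs)$ which is not $U$--torsion. It is also the lowest degree in
which $HF^\infty(M,\fs)\to HF^+(M,\fs)$ is nonzero~\cite{OSabs}. We need the
following facts, in which $U$ acts as zero on $\HFa$.

\begin{enumerate}
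\item[(F1)] \cite{OSfour} If two cobordisms are glued along a rational
homology sphere, a $\SpinC$ structure on the union is a compatible pair, and
its map is the composite. Blowing up with $\langle c_1,E\rangle=2m-1$
multiplies the map by $U^{m(m-1)/2}$.
\item[(F2)] \cite{OSfour,OSabs} If $b_2^+(W)>0$, then $F^\infty_{W,\fu}=0$.
If $W$ is a negative definite cobordism between rational homology spheres
with $b_1(W)=0$, then $F^\infty_{W,\fu}$ is an isomorphism between the
summands belonging to the restrictions of $\fu$.
\item[(F3)] \cite{OSsymp,OSplumb} If $\Sigma\subset W$ is an embedded sphere
of negative square and
$\langle c_1(\fu),\Sigma\rangle+\Sigma^2=2m\geq0$, then
$F^\circ_{W,\fu}=U^mF^\circ_{W,\fu+\PD(\Sigma)}$. (Both maps factor through
the connected sum of the incoming end with the lens space bounding a
neighborhood of $\Sigma$.) For $m<0$ one reverses $\Sigma$ and exchanges the
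two structures.
\item[(F4)] \cite[Section~2]{MO} The surgery exact triangle holds for $HF^-$
completed over $\F[[U]]$. Its maps are the sums, over all $\SpinC$
structures, of the 2--handle cobordism maps.
\end{enumerate}

\subsection{The contact invariant}

We recall some properties of $\ca(\xi)\in\HFa(-Y,\fs(\xi))$ from
\cite{OScontact}. Its image in $HF^+(-Y)$ is $c^+(\xi)$. Its degree is
$-d_3(\xi)$ when $Y$ is a rational homology sphere. It is nonzero (primitive,
over $\Z$) when $\xi$ is Stein fillable. Finally, it is natural under contact
$(+1)$--surgery \cite{OScontact,LS}, so a twist cobordism
$W\colon M_{\phi'}\to M_\phi$ satisfies
\begin{equation}\label{e:nat}
\ca(\xi_\phi)=\sum_{\fu\in\SpinC(W)}\Fa_{W,\fu}\big(\ca(\xi_{\phi'})\big).
\end{equation}
The same holds for $c^+$.

\section{Proof of Theorems~\ref{t:formula} and~\ref{t:vanish}}
\label{s:proof}

\subsection{Generators for the mapping class group}

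Let $\delta_i$ be the right--handed twist parallel to $B_i$, and put
$\ell=\binom n2$. The group $\Gamma_S$ is generated by the central elements
$\delta_i$ and by Artin's generators $t_1,\dots,t_\ell$. The latter are
right--handed twists, one around each pair of holes. In a suitable order they
satisfy the generalized lantern relation (see e.g.~\cite{PV})
\begin{equation}\label{e:lantern}
t_1\cdots t_\ell=\Delta:=\delta_0(\delta_1\cdots\delta_n)^{n-2}.
\end{equation}
A \emph{positive word} is a product of right--handed twists. Since $\Delta$ is
central, \eqref{e:lantern} can be permuted cyclically, so each
$\Delta t_\alpha^{-1}$ is a positive word. A \emph{model} is a mapping class
$\delta_0^{m_0}\cdots\delta_n^{m_n}$ with all $m_i\geq1$. The following is a
well-known variant of \cite[Theorem~3.1]{OSS}.

\begin{lemma}\label{l:gen}
For every $\phi\in\Gamma_S$ there is a positive word $\omega$ such that
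$\omega\phi$ is a model.
\end{lemma}

\begin{proof}
Write $\phi^{-1}$ in the generators, and replace each $t_\alpha^{-1}$ by
$\Delta^{-1}(\Delta t_\alpha^{-1})$. This gives a positive word $\omega$ for
which $\omega\phi$ is a product of powers of the $\delta_i$. Now add boundary
twists to $\omega$.
\end{proof}

\subsection{Model 3--manifolds}

\begin{lemma}\label{l:model}
Let $\psi$ be a model.
\begin{enumerate}
\item The classes $F^-_{X_\psi,\ft}(1)$, for $\ft\in\SpinC(X_\psi)$, generate
the module $HF^-(M_\psi)$.
\item For one of the two coherent orientations of the braid,
$\ca(\xi_\psi)=\Fa_{X_\psi,\ft_0}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $M_\psi$ is the branched double cover of an alternating pretzel
link with parameters $m_0,\dots,m_n$. It is therefore an
$L$--space~\cite{OSbr}.

Let $V$ be the Lefschetz fibration filling $Y_\psi$ whose vanishing cycles are
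the $N=\sum m_i$ boundary parallel curves. It is the union of $S\times D^2$
and the twist cobordism $M_\psi\to M_{\mathrm{id}}$. Since
$X_{\mathrm{id}}\cup(S\times D^2)=S^4$, equation \eqref{e:blow} gives
\[
X_\psi\cup V\cong\#N\mCP,\qquad
\Sigma_i=-\sum_\alpha v_\alpha(i)E_\alpha .
\]
Call $\ft\in\SpinC(X_\psi)$ \emph{small} if it extends to a structure with
$\langle c_1,E_\alpha\rangle=\pm1$ for all $\alpha$. By (F1), the map $V$
induces with such an extension takes $\Fa_{X_\psi,\ft}(1)$ to the generator of
$\HFa(S^3)$. As $M_\psi$ is an $L$--space, the relative invariants of a small
$\ft$ generate $\HFa$ and $HF^-$ in the $\SpinC$ structure
$\ft|_{M_\psi}$.

For (1) it remains to see that every $\SpinC$ structure on $M_\psi$ has a
small extension. Start with any extension $\ft$, and choose integers
$x_0,\dots,x_n$ with
\[
\langle c_1(\ft),\Sigma_i\rangle=(2x_i-m_i)-(2x_0-m_0)\qquad(1\leq i\leq n).
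\]
If $0\leq x_i\leq m_i$ for $0\leq i\leq n$, then $\ft$ is small. Adding one
integer $k$ to all the $x_i$ does not change $\ft$. Replacing $x_i$ by
$x_i-m_ic_i$, for integers with $\sum_{i=0}^nc_i=0$, adds
$\PD(\sum_{i\geq1}c_i\Sigma_i)$ to $\ft$ and does not change its restriction.
Let $k$ be the least integer with
\[
f(k):=\sum_{i=0}^n\Big\lfloor\frac{x_i+k}{m_i}\Big\rfloor\geq0 .
\]
The number of indices with $m_i\mid x_i+k$ is $f(k)-f(k-1)>f(k)$. Take
$c_i=\lfloor(x_i+k)/m_i\rfloor$, and then lower $c_i$ by one at $f(k)$ of those
indices. Now $\sum c_i=0$ and $0\leq x_i+k-m_ic_i\leq m_i$, as required.

For (2), note that $\ft_0$ is small: it extends with
$\langle c_1,E_\alpha\rangle=-1$ for all $\alpha$. The group $H_2(V)$ consists
of the classes $\sum y_\alpha E_\alpha$ with $\sum y_\alpha v_\alpha=0$. The
first Chern class of the Stein structure evaluates on these classes as
$\sum y_\alpha$, up to one overall sign \cite[Section~2]{GGP}. Since $V$ is
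simply connected, our extension restricts on $V$ to the Stein $\SpinC$
structure or to its conjugate. Reversing the braid conjugates $\ft_0$, so we
may assume $\ft_0|_{M_\psi}=\fs(\xi_\psi)$. Both sides of (2) are then
generators of the rank one group $\HFa(M_\psi,\fs(\xi_\psi))$.
\end{proof}

\subsection{Proofs of the theorems and their corollaries}

\begin{proof}[Proof of Theorem~\ref{t:formula}]
Lemma~\ref{l:gen} gives a twist cobordism $W\colon M_\psi\to M_\phi$ with
$\psi$ a model. We use primes for $X_\psi$. By Lemma~\ref{l:model}(2), and by
(F3) with $m=0$ applied to the spheres $\Sigma_i'$, we have
$\ca(\xi_\psi)=\Fa_{X_\psi,\ft_b'}(1)$ for all $b\in\mathcal B$. Thus the term
of \eqref{e:nat} indexed by $\fu$ is zero unless $\fu$ agrees with $\ft_0'$ on
$M_\psi$, and in that case it equals
\[
\Fa_{X_\psi\cup W,\;\ft_b'\cup\fu}(1)\qquad\text{for every }b\in\mathcal B .
\]
Put $y_\alpha=\langle c_1(\ft_0'\cup\fu),E_\alpha\rangle$. By \eqref{e:blow},
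the corresponding number for $\ft_{e_i}'\cup\fu$ is $y_\alpha+2v_\alpha(i)$. By
(F1), the term vanishes unless all these numbers are $\pm1$. Each $v_\alpha$
has an entry equal to $1$, so this forces $y_\alpha=-1$ for all $\alpha$, that
is, $\fu=\fk$.

Hence only the term indexed by $\fk$ can contribute. For $b\in\mathcal B$, the
structure $\ft_b'\cup\fk$ takes the values $\pm1$ on the $E_\alpha$, and it
blows down to $\ft_b$. By (F1) this term is $\Fa_{X_\phi,\ft_b}(1)$. The
remaining assertions hold because cobordism maps commute with the natural maps
$HF^-\to\HFa\to HF^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:vanish}]
Write $F^\circ_b$ for $F^\circ_{X_\phi,\ft_b}$ and $q$ for $q_\phi$. By
Theorem~\ref{t:formula}, $c^+(\xi_\phi)$ is the image in $HF^+$ of
$F^\infty_0(1)$. By (F2) it vanishes unless $A$ is positive semidefinite, which
we now assume.

We claim that $U^{-q(b)}F_b^\infty$ is independent of $b\in\Z^n$. Note that
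\[
\langle c_1(\ft_b),\Sigma_i\rangle+\Sigma_i^2=-2(Ab)_i
=2\big(q(b)-q(b+e_i)\big).
\]
If $A_{ii}>0$, then (F3) shows that the expression is unchanged when $e_i$ is
added to $b$. If $A_{ii}=0$, then the $i^{th}$ row of $A$ vanishes, so
$\ft_{b+e_i}=\ft_b$ and $q(b+e_i)=q(b)$. This proves the claim. If $q(b)<0$ for
some $b$, it follows that
\[
c^+(\xi_\phi)=F_b^+\big(U^{-q(b)}\theta\big)=0 .
\]
In view of \eqref{e:q}, this proves (1).

In (2), $A$ is nondegenerate, hence positive definite. By (F2),
$F_0^-(1)$ is not $U$--torsion, so $\deg\ft_0\leq d(M_\phi,\ft_0|_{M_\phi})$.
Moreover $F_0^\infty(1)$ is the nonzero element of degree $\deg\ft_0$ in
$HF^\infty(M_\phi,\ft_0|_{M_\phi})$. Its image in $HF^+$ is therefore nonzero
exactly when equality holds. Now apply \eqref{e:deg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:obstruction}]
Write $(Y,\xi)=(Y_\phi,\xi_\phi)$. By Theorem~\ref{t:vanish}, $-X_\phi$ is
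positive definite, and it is simply connected by construction. A positive
definite integral lattice of rank $n$ has a characteristic covector of square
at most $n$ \cite{OwSt}. So $\deg\ft\geq0$ for some $\ft\in\SpinC(X_\phi)$, and
(F2) gives $d(-Y,\ft|_Y)\geq0$. This proves (1).

For (2), Donaldson's theorem~\cite{Donaldson} gives a basis $E_1,\dots,E_N$
diagonalizing the intersection form of the closed negative definite manifold
$V\cup X_\phi$. Since $c^+(\xi)\neq0$, Theorem~\ref{t:formula} shows that for
$b\in\mathcal B$ the structure $\ft_b$ extends $\fs(\xi)$ and has degree
$-d_3(\xi)$. Hence $c_1(\fu\cup\ft_b)^2=-N$, and this class takes the values
$\pm1$ on the basis. Choose signs so that $c_1(\fu\cup\ft_0)$ takes the value
$1$ on each $E_\alpha$. Then $1+2\,\Sigma_i\cdot E_\alpha=\pm1$, so the
coordinates of $\Sigma_i$ lie in $\{0,1\}$. Finally, the exact sequence
\[
0\to H_2(V)\to H_2(V\cup X_\phi)\to H_2(X_\phi,\partial X_\phi)
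=\mathrm{Hom}(H_2(X_\phi),\Z)
\]
identifies $H_2(V)$ with the orthogonal complement of the $\Sigma_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nonfill}]
Let $Y_1$ be the $(+2)$--surgery on the right--handed trefoil. It is an
$L$--space with correction terms $-\frac74$ and $-\frac14$. By \cite{LS}, it
carries a contact structure with $\ca\neq0$ but no fillable contact structure.
Let $Y_2$ be the Poincar\'e sphere with its Stein fillable structure, so
$d(Y_2)=2$. The contact connected sum is an $L$--space with $\ca\neq0$, hence
with $c^+\neq0$. It is not fillable, because a filling of a connected sum
yields fillings of the summands~\cite{Eliashberg}. Its correction terms are
$\frac14$ and $\frac74$, so by Corollary~\ref{c:obstruction}(1) it is not
planar.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:surgery}]
Legendrian surgery on a chain $K_1,\dots,K_{14}$ of unknots with
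$\mathrm{tb}=-1$ gives the standard contact structure on $L(15,14)$, which is
supported by an open book with annular pages. Identify the class of the
$i^{th}$ handle with $e_i-e_{i+1}$ in the negative diagonal lattice $\Z^{15}$.

Handle addition and handle subtraction can both be carried out in a Legendrian
surgery diagram without changing the contact manifold~\cite{DG}. Slide $K_5$
over $K_{10}$ so that its class becomes
\[
x=e_5-e_6-e_{10}+e_{11},
\]
and then erase $K_{10}$. The remaining thirteen knots define a Stein domain $V$
with contact boundary $(Y,\xi)$. Legendrian surgery on $K_{10}\subset Y$
returns the lens space. The lattice $\Lambda=H_2(V)$ is spanned by $x$ and by
the three $A_4$ root lattices supported on the blocks $\{1,\dots,5\}$,
$\{6,\dots,10\}$ and $\{11,\dots,15\}$. In particular $Y$ is a rational
homology sphere, and the Stein $\SpinC$ structure on $V$ satisfies the
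hypothesis of Corollary~\ref{c:obstruction}(2).

We claim that, up to permuting and changing the signs of coordinates, every
embedding of $\Lambda$ in a negative diagonal lattice $\Z^N$ is the given one.
The lattice $A_4$ embeds in only one way, using five coordinates, and a vector
of square $-2$ orthogonal to it vanishes on those coordinates. So we may assume
that the three copies of $A_4$ are embedded as given. Let $u_1,u_2,u_3$ be the
sums of the basis vectors in the three blocks. The image of $x$ has the form
$x+\sum\lambda_iu_i+x'$, where $\lambda_i\in\Z$ and $x'$ vanishes on the
blocks. Comparing squares gives
\[
(5\lambda_1^2+2\lambda_1)+(5\lambda_2^2-4\lambda_2)
+(5\lambda_3^2+2\lambda_3)+|x'|^2=0 .
\]
Hence all $\lambda_i$ and $x'$ vanish, proving the claim.

A vector orthogonal to $\Lambda$ takes constant values $y_1,y_2,y_3$ on the
blocks, with $y_1+y_3=2y_2$. If its entries lie in $\{0,\pm1\}$, then
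$(y_1,y_2,y_3)$ is $0$, $\pm(1,1,1)$ or $\pm(1,0,-1)$. Suppose that $\xi$ is
planar. The vectors supplied by Corollary~\ref{c:obstruction}(2) span
$\Lambda^\perp$ rationally, so both nonzero patterns occur among them. The
coordinatewise product of two such vectors has entries of both signs. This
product is unaffected by changing the signs of coordinates, so it cannot come
from two vectors with entries in $\{0,1\}$. Therefore $\xi$ is not planar.
\end{proof}

\section{Proof of Theorem~\ref{t:optimal}}
\label{s:optimal}

By Theorem~\ref{t:vanish}(2), we must bound a correction term. To do so we show
that certain Floer classes of high degree are sums of relative invariants of
$X_\phi$, in the spirit of the calculation for plumbings in \cite{OSplumb}.
Our monodromies will involve a fixed list of left--handed twists, raised to
arbitrarily large powers. The main point is that each power costs only one
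degree in the estimate, whatever its exponent.

All 3--manifolds in this section are rational homology spheres. We write
$HF(M)$ for the completion of $HF^-(M)$, a finitely generated
$\F[[U]]$--module. Its submodules are closed in the $U$--adic topology. For a
cobordism $W$, we write $W_\fu$ for $F^-_{W,\fu}$, and $W_*=\sum_\fu W_\fu$. A
homogeneous element of degree $\nu$ in $HF(M,\fs)$ is said to have \emph{type}
$(\fs,\nu)$.

\subsection{Powers of one Dehn twist}\label{ss:power}

Fix a word in Dehn twists, a position in it, and an essential curve $\gamma$.
Let $\phi_j$ be the result of inserting $t_\gamma^{-j}$ at that position. Fix
$k\geq2$, and assume that $A_{\phi_k}$ is positive definite. Then so is
$A_{\phi_j}$ for $0\leq j\leq k$. Put $M_j=M_{\phi_j}$, and let $M_\infty$ be
the page--framed surgery on $\gamma$, which is independent of $j$. By (F4) we
have exact triangles
\[
HF(M_{j-1})\xrightarrow{\,W_{j,*}\,}HF(M_j)\xrightarrow{\,G_{j,*}\,}
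HF(M_\infty)\xrightarrow{\,H_{j-1,*}\,}HF(M_{j-1}).
\]
Here $W_j$ is a twist cobordism, $G_j$ is the page--framed 2--handle along
$\gamma$, and $H_j$ is $G_j$ with its orientation reversed. All of these handles
are attached within a neighborhood of $\gamma$.

The rational framing of the handle in $G_j$ is
$v_\gamma^TA_{\phi_j}^{-1}v_\gamma>0$. So $M_\infty$ is a rational homology
sphere and $G_j$ is positive definite. The degrees of the maps $G_{j,\fg}$ tend
to $+\infty$, and hence only finitely many of them are nonzero. In a surgery
triangle each handle is a $(-1)$--framed meridian of the previous one. Blowing
down therefore gives
\begin{equation}\label{e:down}
W_j\cup G_j\cong G_{j-1}\#\mCP,\qquad
H_0\cup W_1\cup\dots\cup W_k\cong H_k\#k\mCP .
\end{equation}

\begin{lemma}\label{l:theta}
Let $1\leq j\leq k$, let $Q\subset HF(M_\infty)$ be a submodule, and let
$y\in HF(M_{j-1})$. The following are equivalent:
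\begin{enumerate}
\item[(a)] $G_{j-1,\fg'}(y)\in Q$ for all $\fg'$;
\item[(b)] $G_{j,\fg}W_{j,\ff}(y)\in Q$ for all $\ff$ and $\fg$;
\item[(c)] $G_{j,\fg}W_{j,*}(y)\in Q$ for all $\fg$;
\item[(d)] $G_{j,*}W_{j,\ff}(y)\in Q$ for all $\ff$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:down} and (F1), (a) implies (b). Summing shows that (b) implies (c)
and (d).

Assume (c). The exceptional sphere $E$ in $W_j\cup G_j$ is the union of the
cocore of $W_j$ and the core of $G_j$. Write a $\SpinC$ structure on
$W_j\cup G_j$ as a pair $(\fg',m)$, where $\fg'\in\SpinC(G_{j-1})$ and
$\langle c_1,E\rangle=2m-1$. Two structures agree on $G_j$ exactly when they
differ by a multiple of the class dual to the core of $W_j$. This core meets $E$
once, so with a suitable orientation its dual acts by
$(\fg',m)\mapsto(\fg'+\kappa,m+1)$ for a fixed $\kappa\in H^2(G_{j-1})$. The
class $\kappa$ has infinite order, since otherwise $\PD(E)$ would restrict to a
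torsion class on $G_j$.

Fix $\fg'$, and let $y_r$ be the image of $G_{j-1,\fg'+r\kappa}(y)$ in
$\overline Q=HF(M_\infty)/Q$. Only finitely many $y_r$ are nonzero. Condition
(c), for the restriction of $(\fg'+r\kappa,0)$ to $G_j$, says that
\[
\sum_{m\in\Z}U^{m(m-1)/2}\,y_{r+m}=0\qquad(r\in\Z).
\]
If all the $y_r$ lie in $U^p\overline Q$, then
$y_r+y_{r+1}\in U^{p+1}\overline Q$ for all $r$. Since almost all $y_r$ vanish,
they then all lie in $U^{p+1}\overline Q$. As $\bigcap_pU^p\overline Q=0$, we get
$y_0=0$, which is (a).

The same argument shows that (d) implies (a). One fixes the restriction to
$W_j$, and uses the cocore of $G_j$ in place of the core of $W_j$.
\end{proof}

Let $N_1=HF(M_1)$. For $j\geq2$, let $N_j\subset HF(M_j)$ be the submodule
generated by all the $W_{j,\ff}(N_{j-1})$. Consider the cobordism
$T=G_k\cup H_0\colon M_k\to M_0$. The cocore of $G_k$ and the core of $H_0$ form
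a sphere $\Sigma\subset T$ of square $-k$. Call $\fv\in\SpinC(T)$ \emph{reduced}
if $|\langle c_1(\fv),\Sigma\rangle|\leq k$.

\begin{lemma}\label{l:power}
\begin{enumerate}
\item If $z\in HF(M_k)$ and $T_\fv(z)=0$ for every reduced $\fv$, then
$z\in N_k$.
\item For each reduced $\fv$ there is a $\SpinC$ structure $\fv'$ on
$W_1\cup\dots\cup W_k$ with the same restrictions to $M_0$ and $M_k$, such that
$\deg\fv+\deg\fv'=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K\subset HF(M_\infty)$ be generated by the images of all the
$G_{1,\fg}$. By (F3), each map $T_\fv$ is a power of $U$ times a reduced one. So
$H_{0,*}G_{k,\fg}(z)=0$ for all $\fg$, and by exactness
$G_{k,\fg}(z)\in\mathrm{Im}\,G_{1,*}\subset K$. It therefore suffices to prove
the following for $1\leq j\leq k$:
\begin{quote}
if $z\in HF(M_j)$ and $G_{j,\fg}(z)\in K$ for all $\fg$, then $z\in N_j$.
\end{quote}
This is trivial for $j=1$. Let $j\geq2$, and assume it for $j-1$.

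The equivalence of (a) and (b) in Lemma~\ref{l:theta} shows that
$K=\sum_\fg G_{i,\fg}(N_i)$ for every $i$. Applying (d)$\Rightarrow$(a) with
$Q=G_{j,*}(N_j)$ and $y\in N_{j-1}$ then shows that $K\subset G_{j,*}(N_j)$.
Hence there is $z_0\in N_j$ with $G_{j,*}(z-z_0)=0$. By exactness,
$z-z_0=W_{j,*}(y)$ for some $y$. All the classes $G_{j,\fg}(z-z_0)$ lie in $K$,
so (c)$\Rightarrow$(a) and the inductive hypothesis give $y\in N_{j-1}$. Thus
$z\in N_j$.

(2) Write $\fv=\fg\cup\fh$, and regard $\fg$ also as a $\SpinC$ structure on
$H_k=-G_k$. For $\epsilon\in\{\pm1\}^k$, extend it over $H_k\#k\mCP$ with
$\langle c_1,E_i\rangle=\epsilon_i$. By \eqref{e:down}, this extension splits as
$\fh_\epsilon\cup\fv_\epsilon'$ on $H_0\cup(W_1\cup\dots\cup W_k)$.

In $(G_k\cup H_k)\#k\mCP$ we have $\Sigma=\Sigma_\circ-\sum E_i$, where
$\Sigma_\circ$ is the double of the cocore of $G_k$. The class
$c_1(\fg\cup\fg)$ vanishes on $\Sigma_\circ$, so
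\[
\langle c_1(\fg\cup\fh_\epsilon),\Sigma\rangle=-\sum\epsilon_i .
\]
As $\fv$ is reduced, we can choose $\epsilon$ to make this equal to
$\langle c_1(\fv),\Sigma\rangle$. The structures $\fh$ and $\fh_\epsilon$ agree
on $M_\infty$, so they differ by a multiple of the dual of the cocore of $H_0$.
This cocore meets $\Sigma$ once, and hence $\fh=\fh_\epsilon$. Now
$\fv'=\fv_\epsilon'$ has the required restrictions, and
\[
\deg\fv+\deg\fv'=\deg(G_k,\fg)+\deg(-G_k,\fg)=-\chi(G_k)=-1.\qedhere
\]
\end{proof}

\subsection{Classes of high degree}

Suppose that $A_\phi$ is positive definite. Put
$[\ft]=F^-_{X_\phi,\ft}(1)$, and let $L_\phi\subset HF(M_\phi)$ be the submodule
generated by these classes. Set $\Sigma_0=0$. Call a type $(\fs,\nu)$
\emph{simple} if any two distinct extensions of $\fs$ to $X_\phi$ of degree at
least $\nu$ differ by $\PD(\Sigma_i-\Sigma_j)$ for some $0\leq i,j\leq n$.
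Increasing $\nu$ preserves this property.

\begin{lemma}\label{l:simple}
\begin{enumerate}
\item A $U$--torsion element of $L_\phi$ of simple type is zero.
\item Let $W\colon M_{\phi'}\to M_\phi$ be a twist cobordism, and let
$\fu\in\SpinC(W)$ restrict to $\fs'$ and $\fs$. Then
$W_\fu(L_{\phi'})\subset L_\phi$. If $(\fs,\nu+\deg\fu)$ is simple, then so is
$(\fs',\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any two strands of a pure braid close up to a $(2,2m)$ torus link. When they
are oriented oppositely, this link bounds an annulus. So every class
$\Sigma_i-\Sigma_j$ with $i\neq j$ is represented by an embedded sphere, of
negative square. An element of $L_\phi$ of type $(\fs,\nu)$ is a sum of terms
$U^p[\ft]$ of that type, each with $\deg\ft\geq\nu$. If the type is simple, these
terms are all equal by (F3). They are not torsion, by (F2).

(2) For $\ft'$ extending $\fs'$, let $\ft$ be the blow-down of $\ft'\cup\fu$
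under \eqref{e:blow}. By (F1), $W_\fu[\ft']=U^p[\ft]$ with $p\geq0$, and
$\deg\ft\geq\deg\ft'+\deg\fu$. Adding $\PD(\Sigma_i')$ to $\ft'$ adds
$\PD(\Sigma_i)$ to $\ft$. Since the classes $\PD(\Sigma_i)$ are linearly
independent, both assertions follow.
\end{proof}

Assume now that $n\geq3$. For $I\subset\{1,\dots,\ell\}$, let
$\beta_I=\prod_{\alpha\in I}t_\alpha^{-1}$, with the factors in increasing order.
Then $\beta_I^{-1}$ is a positive word. By \eqref{e:lantern} there is a positive
word $\sigma_I$ with $\sigma_I\beta_I^{-1}=\Delta^{|I|}$. Define the positive
word
\[
\rho=\prod_I\big(\sigma_I\,\beta_I^{-1}\big),
\]
where the subsets $I$ are taken in any fixed order. It represents a power of
$\Delta$.

For $0\leq r\leq\ell$, let $\mathcal W_r$ be the set of words
\[
\phi=\rho^{s}\;t_1^{-k_1}\cdots t_\ell^{-k_\ell}\;
\delta_0^{m_0}\cdots\delta_n^{m_n}
\]
such that $A_\phi$ is positive definite, $s\geq0$, all $m_i\geq1$, all
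$k_\alpha\geq0$, and $k_\alpha\leq1$ for $\alpha>r$. Let
$R^p\colon M_{\rho^p\phi}\to M_\phi$ be the twist cobordism which cancels the
letters of $\rho^p$ one by one, starting from the left.

\begin{prop}\label{p:main}
Let $\phi\in\mathcal W_r$, and let $z\in HF(M_\phi)$ be an element of type
$(\fs,\nu)$ which lies in the image of $R^{2^r}_\fu$ for some $\fu$. If
$(\fs,\nu-r)$ is simple, then $z\in L_\phi$.
\end{prop}

\begin{proof}
We use induction on $r$. If $r=0$, then $t_1^{-k_1}\cdots t_\ell^{-k_\ell}$ is
some $\beta_I$. Let $\rho'$ be the final segment of $\rho$ which begins with the
factor $\beta_I^{-1}$. It represents $\beta_I^{-1}$ times a non-negative power of
$\Delta$, so $\rho'\phi$ is a model. The cobordism $R^1$ passes through
$M_{\rho'\phi}$, and $HF(M_{\rho'\phi})=L_{\rho'\phi}$ by
Lemma~\ref{l:model}(1). Lemma~\ref{l:simple}(2) gives $z\in L_\phi$.

Let $r\geq1$, and put $p=2^{r-1}$ and $k=k_r$. If $k\leq1$, the inductive
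hypothesis applies directly, so assume $k\geq2$. Let $\phi_j$ be the word $\phi$
with $k_r$ replaced by $j$. Then $\phi_0$, $\phi_1$ and $\rho^p\phi_0$ belong to
$\mathcal W_{r-1}$. We apply Subsection~\ref{ss:power} to the curve of $t_r$, in
each of the three families $\rho^{2p}\phi_j$, $\rho^p\phi_j$ and $\phi_j$.

The handles of $R^p$ are disjoint from a neighborhood of this curve. They can
therefore be attached either before or after those of $T$ or of the $W_j$. By
(F1), a composite of maps in fixed $\SpinC$ structures can be rewritten in the
opposite order, again in fixed $\SpinC$ structures.

Factor $R^{2p}$ into two cobordisms of the form $R^p$. This gives homogeneous
classes
\[
z''\in HF(M_{\rho^{2p}\phi}),\qquad
z'=R^p_{\fu'}(z'')\in HF(M_{\rho^p\phi}),\qquad z=R^p_{\fu_0}(z').
\]
Let $(\fs',\nu')$ be the type of $z'$. By Lemma~\ref{l:simple}(2),
$(\fs',\nu'-r)$ is simple.

We claim that $T_\fv(z')=0$ for every reduced $\fv$. We may assume that $\fv$
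restricts to $\fs'$. Let $(\fs_0,\nu_0)$ be the type of
$T_\fv(z')\in HF(M_{\rho^p\phi_0})$, so that $\nu_0=\nu'+\deg\fv$. The structure
$\fv'$ from Lemma~\ref{l:power}(2) joins $\fs_0$ to $\fs'$, and
\[
\nu_0-(r-1)+\deg\fv'=\nu'-r .
\]
Hence $(\fs_0,\nu_0-(r-1))$ is simple, by Lemma~\ref{l:simple}(2). Reordering the
handles shows that $T_\fv(z')=T_\fv R^p_{\fu'}(z'')$ is in the image of one of the
maps of $R^p\colon M_{\rho^{2p}\phi_0}\to M_{\rho^p\phi_0}$. By induction, it
belongs to $L_{\rho^p\phi_0}$. It is also $U$--torsion, by (F2), since
$b_2^+(T)>0$. So it vanishes by Lemma~\ref{l:simple}(1), proving the claim.

By Lemma~\ref{l:power}(1), we have $z'\in N_k$. Put $W=W_2\cup\dots\cup W_k$.
Taking homogeneous components, we write $z'$ as a finite sum of terms $W_\ff(y)$
of type $(\fs',\nu')$, with $y\in HF(M_{\rho^p\phi_1})$ homogeneous. Reordering the
handles again, $z$ is a sum of terms
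\[
R^p_{\fu_0}W_\ff(y)=W_{\ff_1}R^p_{\fu_1}(y)
\]
of type $(\fs,\nu)$. If $R^p_{\fu_1}(y)\in HF(M_{\phi_1})$ has type
$(\fs_1,\nu_1)$, then $(\fs_1,\nu_1-r)$ is simple by Lemma~\ref{l:simple}(2). By
induction $R^p_{\fu_1}(y)\in L_{\phi_1}$. A last application of
Lemma~\ref{l:simple}(2) gives $z\in L_\phi$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:optimal}]
If $n\leq2$, then $\Gamma_S$ is generated by boundary twists, and the hypermetric
inequalities say that $\phi_0$ is a positive word. Then $\xi_{\phi_0}$ is Stein
fillable, and we take $C=0$.

Let $n\geq3$, and put $\tau=\delta_0\cdots\delta_n$. Choose a word
\[
\phi=t_1^{-k_1}\cdots t_\ell^{-k_\ell}\,\delta_0^{m_0}\cdots\delta_n^{m_n}
\]
with the same image as $\tau^\ell\phi_0$ in the abelianization of $\Gamma_S$. By
\eqref{e:lantern}, we may add $1$ to every $k_\alpha$ and multiply by $\Delta$
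without changing this image. So we can arrange that all $k_\alpha\geq0$ and all
$m_i\geq1$. We have
\[
q_\phi(b)=q_{\phi_0}(b)+\ell\sum_{i=0}^n\binom{b_i}2,\qquad q_{\phi_0}\geq0 .
\]
It follows that $A_\phi$ is positive definite, so $\phi\in\mathcal W_\ell$. It also
follows that $q_\phi\geq\ell$ outside $\mathcal B$.

Let $\fs=\ft_0|_{M_\phi}$ and $\nu=\deg\ft_0$. The extensions of $\fs$ to $X_\phi$
are the $\ft_b$. By \eqref{e:deg}, their degree is $\nu$ for $b\in\mathcal B$ and
at most $\nu-2\ell$ otherwise. Therefore $(\fs,\nu+2-\ell)$ is simple, and $L_\phi$
has no nonzero element of type $(\fs,\nu+2)$.

Put $\phi'=\rho^{2^\ell}\phi$, and suppose that $c^+(\xi_{\phi'})=0$. By
Theorem~\ref{t:vanish}(2) and its proof, the correction term of $M_{\phi'}$ in the
structure $\ft_0'|_{M_{\phi'}}$ exceeds $\deg\ft_0'$ by a positive even integer.
So there is a non-torsion class $z''$ of degree $\deg\ft_0'+2$ in this $\SpinC$
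structure. The map $R^{2^\ell}_\fk$ takes $[\ft_0']$ to $[\ft_0]$, and by (F2) it
takes $z''$ to a non-torsion class of type $(\fs,\nu+2)$.
Proposition~\ref{p:main} places this class in $L_\phi$, a contradiction. Hence
$c^+(\xi_{\phi'})\neq0$.

In the abelianization, $\phi'$ differs from $\phi_0$ by $\rho^{2^\ell}\tau^\ell$.
This is a product of boundary twists depending only on $n$. Multiply $\phi'$ by
further right--handed boundary twists so that the difference becomes $\tau^C$. By
naturality the contact invariant remains nonzero. Since $w_\tau(i,j)=2$ for all
$i<j$, the first assertion follows.

Apply this assertion to $\phi_0^k$, divide by $k$, and let $k\to\infty$. We see that
the closed cone in the statement contains every hypermetric $w_{\phi_0}$. The
functions $w_\phi$ form a lattice of full rank. The hypermetric cone contains
$w_{t_\gamma}$ for every $\gamma$, so it has nonempty interior, and it is the
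closure of the cone on its lattice points. This gives one inclusion, and
Theorem~\ref{t:vanish}(1) gives the other.
\end{proof}

\end{document}
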